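# The Kupka–Smale theorem for the Navier–Stokes equations with a steady force

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foias and Temam proved in 1977 that stationary solutions of the Navier–Stokes equations are non-degenerate for a generic time-independent force. We prove the full Kupka–Smale property on the two- and three-dimensional torus: all equilibria and periodic orbits are hyperbolic, and their stable and unstable manifolds meet transversally. This holds for a prevalent set of analytic forces and for a residual set of Sobolev or smooth forces, at any viscosity and with no restriction on the size of the force. A steady force tests only the time average of an adjoint solution. We show that, for almost every force, if this average vanishes then so do the conditional averages given local measurements of the flow. Almost sure injectivity of the measurements then shows that the adjoint solution is zero.

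## 1. Introduction

### 1.1. General background

The theorem of Kupka and Smale [Ku63, Sm63] states that, for a generic vector field on a compact manifold, all equilibria and periodic orbits are hyperbolic and their invariant manifolds are transverse. It is a starting point of the theory of generic dynamical systems, and it supplies the hypothesis on periodic points in delay embedding theorems (see [BGS22]). Its proof uses arbitrary local perturbations of the vector field. These destroy the form of a partial differential equation, so each class of equations needs its own argument.

For scalar parabolic equations with a generic nonlinearity, the property was proved by Brunovský and Poláčik [BP97] in the gradient case and by Joly and Raugel [JR10] on the circle. For non-gradient equations in higher dimension, Brunovský, Joly and Raugel [BJR22] proved generic transversality and left the hyperbolicity of periodic orbits open. In these works the perturbation may depend on the state of the system.

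For the Navier–Stokes equations the nonlinearity is fixed, and the natural parameter is the force. Foias and Temam [FT77] showed that for a generic steady force the stationary solutions are non-degenerate and finite in number. Saut and Temam [ST80] proved an analogue for generic boundary data. To our knowledge, no such result has been available for periodic or connecting orbits of the autonomous equations, even in dimension two. Delay embedding theorems for dissipative equations avoid the question by using short delays and lower bounds on periods [Ro05, KKZ21].

In this paper we prove the Kupka–Smale theorem for the Navier–Stokes equations with periodic boundary conditions, in dimensions two and three.

### 1.2. The Kupka–Smale problem

Fix $N\in\{2,3\}$ and $\nu>0$, and let $\mathbb T^N=(\mathbb R/2\pi\mathbb Z)^N$. We write $H^m$ for the Sobolev space of real, divergence-free vector fields of zero mean on $\mathbb T^N$, and $H^\infty=\bigcap_m H^m$. For $\rho>0$, let $G_\rho$ be the Hilbert space of those $f\in H^0$ with $\sum_k e^{2\rho|k|}|\hat f_k|^2<\infty$. Its elements are real analytic.

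Let $\mathbb P$ be the orthogonal projection onto $H^0$ and $B(u,v)=\mathbb P(u\cdot\nabla)v$. For $f\in H^1$, the equation

$$\partial_tu-\nu\Delta u+B(u,u)=f \tag{1.1}$$

generates a smooth local semiflow $S^t$ on $H^2$, which is global for $N=2$. By a solution we always mean a strong one.

**Definition 1.1.** A *critical element* is an equilibrium or a non-stationary periodic orbit. An equilibrium is *hyperbolic* if its linearization has no eigenvalue on the imaginary axis. An orbit of least period $T$ is *hyperbolic* if $1$ is an algebraically simple eigenvalue of $dS^T$ and no other eigenvalue has modulus $1$.

A *connecting orbit* is a solution $u$ on $\mathbb R$ which tends to critical elements $\mathcal O_\pm$ as $t\to\pm\infty$. If $\mathcal O_\pm$ are hyperbolic, it is called *transverse* if for large $t$

$$dS^{2t}\big(T_{u(-t)}W^u_{\rm loc}(\mathcal O_-)\big)+T_{u(t)}W^s_{\rm loc}(\mathcal O_+)=H^2 .$$

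The force $f$ is *Kupka–Smale* if all critical elements are hyperbolic and all connecting orbits are transverse.

The difficulty of the problem is the following. A degenerate orbit carries a non-zero solution $\varphi(x,t)$ of the adjoint linearized equation. The usual transversality argument needs a perturbation $g$ with $\iint\varphi\cdot g\,dx\,dt\neq0$. If $g$ is independent of time, this requires $\int\varphi\,dt\ne0$, and there is no evident reason why this average should be non-zero.

### 1.3. Main results

**Theorem 1.2 (Kupka–Smale theorem for the Navier–Stokes equations).** *Let $N\in\{2,3\}$ and $\nu,\rho>0$. The set of Kupka–Smale forces is*

*(a) prevalent in $G_\rho$;*

*(b) residual in $G_\rho$ and in $H^m$ for every $1\le m\le\infty$.*

**Corollary 1.3 (Finiteness of periodic orbits).** *For the forces of Theorem 1.2 and every $T>0$, each bounded subset of $H^2$ contains only finitely many equilibria and periodic orbits of period at most $T$. For $N=2$ the boundedness condition can be dropped. In that case, for all $\tau>0$ outside a countable set, the periodic points of $S^\tau$ are just the finitely many equilibria.*

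**Remark 1.4.** No global regularity is assumed for $N=3$. We do not treat no-slip boundary conditions, and we prove prevalence only in the analytic classes.

One step of the proof (Lemma 5.1) follows the work of Barański, Gutman and Śpiewak [BGS20, BGS22] on prediction from time-delayed measurements. Their idea is that a measurement need only be injective *almost surely*, which can be checked by fixing one point and using Fubini's theorem. The conditional measures on its fibres are then Dirac masses, so conditional averages are pointwise values. We apply this to Lebesgue measure on one orbit. The measurement consists of two velocity components and some of their derivatives at one point of the torus. Injectivity outside a small set also plays a role in [BP97, BJR22].

It remains to pass from the total average of $\varphi$ to its conditional averages. This is the main new step (Theorem 4.1). For almost every force, an identity satisfied by an orbit can be differentiated with respect to the force. Differentiating along rapidly oscillating forces gives new identities, weighted by the velocity, and iteration produces all polynomial weights.

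Rapidly oscillating solutions were used in genericity arguments by Henry [He05]. The iteration is similar in spirit to the generation of new directions by the nonlinearity in [AS05, HM06], where the forces depend on time.

### Organization of the paper

Section 2 collects the tools. Section 3 reduces every failure of the Kupka–Smale property to a solution of an extended system, called a defect. Section 4 shows that the conditional averages associated with a defect vanish for almost every force. Section 5 proves almost sure injectivity and completes the proofs.

## 2. Preliminaries

### 2.1. Prevalence and a Sard lemma

We use three facts about prevalence in a separable Banach space [HSY92]. If a Borel set meets every line parallel to a fixed vector in a null set, then its complement is prevalent. Countable intersections of prevalent sets are prevalent. Prevalent sets are dense.

We call a bounded operator *semi-Fredholm* if it has finite-dimensional kernel and closed range. The dimension of the kernel is upper semicontinuous on such operators. The following variant of the Sard–Smale theorem [Sm65] has no surjectivity assumption.

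**Lemma 2.1.** *Let $\mathcal X,\mathcal Y$ be separable real Hilbert spaces and $\mathcal U\subset\mathcal X$ an open set. Let $\mathcal G\colon\mathcal U\to\mathcal Y$ be a $C^\infty$ map such that $d\mathcal G(X)$ is semi-Fredholm for every $X$.*

*(a) $\mathcal G$ maps $F_\sigma$ sets onto $F_\sigma$ sets.*

*(b) For $g\in\mathcal Y\setminus\{0\}$, let $Z=\{X:g\notin\operatorname{ran}d\mathcal G(X)\}$. Then $\mathcal G(Z)$ is an $F_\sigma$ set which meets every line parallel to $g$ in a null set.*

*Proof.* Let $\pi$ be the orthogonal projection onto $\ker d\mathcal G(X_0)$. On a small closed ball around $X_0$,

$$\|X-X'\|\le C\|\mathcal G(X)-\mathcal G(X')\|+C\|\pi(X-X')\|.$$

Hence $\mathcal G$ is a closed map on this ball. Countably many such balls cover $\mathcal U$, which gives (a).

Put $A(X)(\dot X,\dot a)=d\mathcal G(X)\dot X-\dot ag$. Then

$$Z=\bigcup_n\{\dim\ker d\mathcal G\ge n\}\cap\{\dim\ker A\le n\}.$$

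So $Z$ is $F_\sigma$, and so is $\mathcal G(Z)$.

Fix $y\in\mathcal Y$. Let $\Sigma_n$ be the set of pairs $(X,a)$ with $\mathcal G(X)=y+ag$ and $\dim\ker A(X)=n$. Take $(X_0,a_0)\in\Sigma_n$ and let $\pi'$ be the orthogonal projection onto $\operatorname{ran}A(X_0)$. Near $(X_0,a_0)$, the equation $\pi'(\mathcal G(X)-y-ag)=0$ defines a smooth $n$-dimensional manifold $M$ containing $\Sigma_n$.

At points of $\Sigma_n$, the tangent space of $M$ contains $\ker A(X)$, and so equals it. If $X\in Z$, then $\dot a=0$ on $\ker A(X)$, so $(X,a)$ is a critical point of the function $a$ on $M$. By Sard's theorem, the corresponding values of $a$ form a null set. Countably many such manifolds cover $\bigcup_n\Sigma_n$. ∎

### 2.2. Standard facts on the Navier–Stokes equations

Write $((\nabla u)^T\varphi)_i=\sum_j\partial_iu_j\,\varphi_j$. The linearized equation along a solution $u$ and its adjoint are

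$$\partial_tW-\nu\Delta W+B(u,W)+B(W,u)=0, \tag{2.1}$$

$$-\partial_t\varphi-\nu\Delta\varphi+\mathbb P\big[-(u\cdot\nabla)\varphi+(\nabla u)^T\varphi\big]=0. \tag{2.2}$$

We use parabolic regularity and the following facts.

**(F1)** Solutions of (1.1) are unique both forward and backward in time [CF88].

**(F2)** If $f\in G_\rho$ and $u$ is a solution on $\mathbb R$ bounded in $H^2$, then $u$ is bounded in $G_{\rho'}$ for some $\rho'>0$ [FT89].

In the situation of (F2), every solution of (2.1) on $\mathbb R$ is also analytic in $x$. Indeed, take $0<\rho''<\rho'$ and put $\|W\|_t=\|e^{\rho''t|\nabla|}W\|_{L^2}$. For $0\le t\le1$, Galerkin approximations satisfy

$$\tfrac12\tfrac d{dt}\|W\|_t^2+\nu\|\nabla W\|_t^2\le C\|W\|_t\|\nabla W\|_t ,$$

and Gronwall's inequality applies.

**(F3)** A hyperbolic critical element is an isolated invariant set. If $u$ connects hyperbolic elements $\mathcal O_\pm$, there are solutions $u_\pm$ lying on $\mathcal O_\pm$ such that $u-u_\pm$ decays exponentially as $t\to\pm\infty$. If $u$ is not transverse, then (2.2) has a non-zero solution on $\mathbb R$ which decays exponentially in both directions.

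This is part of the standard theory of semilinear parabolic equations; see [He81, Chapters 5–8] and, for the form used here, [BJR22]. We recall the reason for the last assertion. The two subspaces in Definition 1.1 consist of values of solutions of (2.1) that are bounded in the past and in the future, respectively. Non-transversality gives a non-zero functional annihilating both. Near $+\infty$ the forward bounded solutions have a finite-dimensional complement which contracts exponentially backward in time. Near $-\infty$ the backward bounded solutions have a complement which contracts exponentially forward in time. Transporting the functional along these complements gives $\varphi$.

### 2.3. A plane of measurements

For $N=2$, let $\Pi=\mathbb R^2$. For $N=3$, choose an orthonormal frame $e_1,e_2,e_3$ such that the coordinates of $e_3$ are rationally independent, and let $\Pi$ be the span of $e_1,e_2$. From now on, components and partial derivatives refer to this frame. Terms with index $3$ are omitted when $N=2$.

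Put $\partial=\frac12(\partial_1-i\partial_2)$ and $\bar\partial=\frac12(\partial_1+i\partial_2)$. For a vector field $W$, put $W^z=W_1+iW_2$ and $W^{\bar z}=W_1-iW_2$. Then

$$W\cdot\nabla=W^z\partial+W^{\bar z}\bar\partial+W_3\partial_3,\qquad \operatorname{div}W=\partial W^z+\bar\partial W^{\bar z}+\partial_3W_3,$$

$$\Delta=4\partial\bar\partial+\partial_3^2,\qquad(\nabla p)^z=2\bar\partial p,\qquad(\nabla p)^{\bar z}=2\partial p .$$

Let $W_\Pi=(W_1,W_2)$. We denote by $j^nW(x)$ the collection of derivatives of $W_\Pi$ along $\Pi$ at $x$, of order at most $n$.

**Lemma 2.2.** *Let $W\in H^1$.*

*(a) If $W$ is analytic and $j^nW(x)=0$ for one $x$ and all $n$, then $W=0$.*

*(b) If $\partial W^{\bar z}=0$, then $W=0$.*

*Proof.* For $N=3$, no non-zero integer vector is parallel or orthogonal to $e_3$. In case (a), $W_\Pi$ vanishes on the plane $x+\Pi$, which is dense in $\mathbb T^N$. In case (b), the Fourier multiplier of $\partial$ is non-zero at every non-zero frequency, so $W^{\bar z}=0$. In both cases $W_\Pi=0$. Then $\partial_3W_3=0$, which gives $W_3=0$. ∎

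By (a), linearly independent analytic fields have linearly independent jets $j^n$ at any given point, once $n$ is large.

### 2.4. Conditional averages

The next lemma is an analogue of the principle of [BGS22]. There it is obtained from the topological Rokhlin theorem [Si12]. In our setting it has a direct proof.

**Lemma 2.3.** *Let $I$ be a circle or a line, and let $\gamma\colon I\to\mathbb R^M$ be bounded, continuous and injective on a set of full measure. If $w\in L^1(I)$ and $\int_Iw\,Q(\gamma)\,ds=0$ for every polynomial $Q$, then $w=0$ almost everywhere.*

*Proof.* The measure $\gamma_*(w\,ds)$ vanishes by the Weierstrass theorem. If $K$ is a compact subset of the set of injectivity, then $\gamma^{-1}(\gamma(K))$ differs from $K$ by a null set. Hence $\int_Kw\,ds=0$ for all such $K$. ∎

## 3. Reduction to defects

### 3.1. The extended system

To treat a solution together with Floquet solutions along it, we use the commutative algebra $\mathbb A=\mathbb R\oplus\mathbb R^d$ with product

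$$(a,b)(a',b')=(aa',ab'+a'b)$$

and unit $\mathbf 1=(1,0)$. A polynomial $Q$ evaluated at $(a,b)$ gives $(Q(a),dQ(a)b)$. The algebra acts on its dual $\mathbb A^*$ by transposition. For $d=2$, let $\mathsf J$ vanish on $\mathbb R\mathbf 1$ and rotate $\mathbb R^2$ by $\pi/2$.

We consider the following types of problems. Each has a time domain $I$, a parameter $\lambda$ and a time derivative $\Theta$.

| type | $I$ | $d$ | $\lambda$ | $\Theta$ |
|---|---|---|---|---|
| E0 | a point | 0 | none | $0$ |
| E2 | a point | 2 | $\theta$ | $\theta\mathsf J$ |
| P0 | $\mathbb R/\mathbb Z$ | 0 | $\alpha$ | $\alpha\partial_s$ |
| P1 | $\mathbb R/\mathbb Z$ | 1 | $\alpha$ | $\alpha\partial_s$ |
| P2 | $\mathbb R/\mathbb Z$ | 2 | $\alpha,\theta$ | $\alpha\partial_s+\theta\mathsf J$ |
| C$_\varepsilon$ | $\mathbb R$ | 0 | $\alpha_-,\alpha_+$ | $\alpha(s)\partial_s$ |

Here $\varepsilon>0$ is rational and

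$$\alpha(s)=1+(\alpha_--1)\omega_-(s)+(\alpha_+-1)\omega_+(s).$$

The function $\omega_+$ is smooth and non-decreasing, equal to $0$ for $s\le0$ and to $1$ for $s\ge1$, and $\omega_-(s)=\omega_+(-s)$. An integral over a point means evaluation.

The unknown is $X=(U,\Phi,\lambda)$. Here $U=(u,v_1,\dots,v_d)$ is an $\mathbb A$-valued vector field and $\Phi=(\varphi_0,\dots,\varphi_d)$ is an $\mathbb A^*$-valued one. In type P1, the components with index $1$ are antiperiodic instead of periodic. Define

$$\begin{aligned}
\mathcal N(U,\lambda)&=\Theta U-\nu\Delta U+B(U,U),\\
\mathcal LW&=\Theta W-\nu\Delta W+B(U,W)+B(W,U),\\
\mathcal L^*\Phi&=\Theta^*\Phi-\nu\Delta\Phi+\mathbb P\big[-(U\cdot\nabla)\Phi+(\nabla U)^T\Phi\big].
\end{aligned}$$

The operators $\Theta^*$ and $\mathcal L^*$ are the transposes of $\Theta$ and $\mathcal L$ for the pairing $\int_I\int_{\mathbb T^N}\langle\Phi,W\rangle\,dx\,ds$. The *extended system* is

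$$\mathcal F(X):=\big(\mathcal N(U,\lambda),\ \mathcal L^*\Phi\big)=(f\mathbf 1,0). \tag{3.1}$$

Introduce the physical time $t$ by $ds/dt=\alpha$. The first equation then says that $u$ solves (1.1) and that the components of $v=(v_1,\dots,v_d)$ solve (2.1). For $d=2$, the latter holds after multiplying $v$ by $e^{\theta t\mathsf J}$.

For an integer $m\ge1$, we define the spaces as follows.

- In types E, the components of $U,\Phi$ lie in $H^{m+2}$, and those of $\mathcal F$ in $H^m$.
- In types P, they lie in $L^2(I;H^{m+2})\cap W^{1,2}(I;H^m)$ and in $L^2(I;H^m)$, respectively.
- In type C$_\varepsilon$, call $h$ *decaying* if $\cosh(\varepsilon s)h$ lies in the corresponding space over $\mathbb R$. We require $\Phi$ to be decaying and
$$u=\omega_-u_-+\omega_+u_++u_0,$$
where $u_\pm$ are $1$-periodic and $u_0$ is decaying. The second component of $\mathcal F$ is decaying, and the first has the same form as $u$.

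This gives a map $\mathcal F\colon\mathcal X^m\to\mathcal Y^m$ between separable Hilbert spaces.

Let $\mathcal U^m\subset\mathcal X^m$ be the set where $\alpha$, or $\alpha_\pm$, are positive. In type C$_\varepsilon$, we also require that the $1$-periodic operators $\mathcal L_\pm$ associated with $(u_\pm,\alpha_\pm)$ have no Floquet multiplier of modulus $e^{\varepsilon}$ or $e^{-\varepsilon}$.

**Lemma 3.1.** *(a) The set $\mathcal U^m$ is open, $\mathcal F$ is smooth, and $d\mathcal F(X)$ is semi-Fredholm for $X\in\mathcal U^m$.*

*(b) In types E and P, the operator $\mathcal L$ is Fredholm of index zero, and the annihilator of its range is $\ker\mathcal L^*$.*

*(c) If $f\in H^\infty$, then a solution $X\in\mathcal U^1$ of (3.1) is smooth, and all its derivatives in $x$ and $s$ lie in the above spaces for every $m$.*

*Proof.* The components of $U$ and $\Phi$ are bounded and continuous with values in $H^{m+1}$, and the Sobolev space of order $m+1$ is an algebra. Hence $\mathcal F$ is a continuous polynomial map. The terms of $\mathcal L$ and $\mathcal L^*$ containing $U$ are bounded from $L^2(I;H^{m+1})$ to $L^2(I;H^m)$.

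In types E and P, the operator $-\nu\Delta$, respectively $\pm\alpha\partial_s-\nu\Delta$, is invertible by Fourier series. The remaining terms are compact. So $\mathcal L$ and $\mathcal L^*$ have index zero. The kernel of each annihilates the range of the other, and comparing dimensions gives (b).

In type C$_\varepsilon$, the condition on multipliers says that $\mathcal L_\pm$ are invertible on the circle after replacing $\partial_s$ by $\partial_s+\zeta$, where $|\operatorname{Re}\zeta|=\varepsilon$ and $0\le\operatorname{Im}\zeta\le2\pi$. This condition is open. By the Floquet–Bloch decomposition, it implies that $\mathcal L_\pm$ and their transposes are invertible on the line with either weight $e^{\varepsilon s}$ or $e^{-\varepsilon s}$.

For large $|s|$, the operator $\mathcal L$ is a small perturbation of $\mathcal L_\pm$. A partition of unity in $s$, with the parabolic estimate on the bounded part, therefore gives

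$$\|W\|\le C\|\mathcal LW\|+C\|W\|_{L^2([-\ell,\ell];H^{m+1})}$$

for some $\ell$ and all decaying $W$. The last seminorm is compact, so $\mathcal L$ is semi-Fredholm on decaying fields. The same holds for $\mathcal L^*$.

In every type, apart from the finite-dimensional variable $\lambda$, the operator $d\mathcal F$ is block triangular with the operators just considered on the diagonal. This proves (a).

For (c), the tame product estimate shows that the quadratic terms map $\mathcal X^m$ into $\mathcal Y^{m+1}$. Thus each application of regularity for the heat equation gains one spatial derivative. In type C$_\varepsilon$, apply it first to $u_\pm$, then to $u_0$ and $\Phi$ on unit intervals, and sum with the weight. Derivatives in $s$ are obtained from the equations. ∎

### 3.2. Defects

**Definition 3.2.** A *defect* of $f$ is a solution $X\in\mathcal U^1$ of (3.1), of any type, with the following properties.

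- (D1) $\Phi\ne0$, and $\Phi$ annihilates the range of $d\mathcal N(U,\lambda)$.
- (D2) In types P, $u$ has no period $1/n$ with $n\ge2$. In type C$_\varepsilon$, $u_0\not\equiv0$ on $[1,\infty)$.
- (D3) If $d\ge1$, then $v\neq0$. Moreover, $\theta\ne0$ in type E2, and $\theta/\alpha\notin\pi\mathbb Z$ in type P2.

By (D2) and (F1), in types P and C the map $s\mapsto u(s)$ is injective and $\partial_su(s)\ne0$ for all $s$. In type C this uses the fact that a decaying difference of two periodic functions is zero.

By (D3), in types P the fields $\partial_su(s),v_1(s),\dots,v_d(s)$ are linearly independent for each $s$. Indeed, they correspond to the distinct multipliers $1$ and $-1$, or $1$ and $e^{\pm i\theta/\alpha}$. Likewise, $v_1,v_2$ are independent in type E2.

**Proposition 3.3.** *(a) Every force $f\in H^1$ which is not Kupka–Smale has a defect.*

*(b) The forces which have a defect form an $F_\sigma$ subset of $H^1$.*

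*Proof.* (a) In types E and P, the index of $d\mathcal N$ equals the number of parameters. If the dimension of its kernel is larger, Lemma 3.1(b) gives $\Phi\in\ker\mathcal L^*$ satisfying (D1). For a periodic orbit of least period $T$, we take $\alpha=1/T$. The possible failures of hyperbolicity are as follows.

- *Eigenvalue $0$ at an equilibrium.* Use type E0. The kernel is non-trivial.
- *Non-zero imaginary eigenvalue at an equilibrium.* Use type E2, with $v$ given by the eigenfunction. The kernel contains $(0,v)$ and $(0,\mathsf Jv)$.
- *Multiplier $1$ not simple.* Use type P0. The kernel contains $\partial_su$. Either there is a second periodic solution of (2.1), or there is a solution with $W(t+T)=W(t)+T\partial_tu(t)$. In the latter case, $W-t\partial_tu$ together with $\dot\alpha=\alpha$ is a second element of the kernel.
- *Multiplier $-1$.* Use type P1. The kernel contains $\partial_sU$ and $(0,v)$.
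- *Non-real multiplier of modulus $1$.* Use type P2. The kernel contains $\partial_sU$, $(0,v)$ and $(0,\mathsf Jv)$.

In each case the kernel has dimension larger than the number of parameters, so we obtain a defect.

Suppose now that all critical elements are hyperbolic and $u$ is a non-transverse connecting orbit. Then $u$ does not lie on $\mathcal O_+$. Take $u_\pm$ and $\varphi$ from (F3). Let $\alpha_\pm$ be the reciprocals of the periods, or $1$ for an equilibrium, and put $\Phi=\varphi/\alpha(s)$. For small rational $\varepsilon$, we obtain a solution of (3.1) in $\mathcal U^1$ of type C$_\varepsilon$. It satisfies (D2) by (F1).

The field $\Phi$ annihilates the range of $\mathcal L$ by integration by parts. The function $\int\varphi\cdot\partial_tu\,dx$ is constant in time and tends to zero, so it vanishes. Hence $\Phi$ also annihilates $\partial\mathcal N/\partial\alpha_\pm$, and (D1) holds.

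(b) The annihilation condition is closed, and the other conditions in (D1)–(D3) are open. For (D2), note that a limit of functions with periods $1/n_j\to0$ is constant. Now apply Lemma 2.1(a) to each of the countably many types. ∎

## 4. Vanishing of the conditional averages

Put

$$y=-\frac{U^{\bar z}}{4\nu},\qquad \bar y=-\frac{U^z}{4\nu},\qquad w=\partial\Phi^{\bar z}.$$

Let $\mathcal R$ be the countable algebra of polynomials with rational coefficients in the symbols $\partial^a\bar\partial^by$ and $\partial^a\bar\partial^b\bar y$. It carries the derivations $\partial,\bar\partial$ and a conjugation. For $Q\in\mathcal R$ and a function $\Psi$ with values in the complexification of $\mathbb A^*$, write

$$[\Psi,Q](x)=\int_I\langle\Psi(x,s),Q(x,s)\rangle\,ds .$$

**Theorem 4.1 (Vanishing of the conditional averages).** *There is a prevalent set $S\subset G_\rho$ such that every defect of every $f\in S$ satisfies $[w,Q]\equiv0$ for all $Q\in\mathcal R$.*

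The proof has three steps. First we show that identities of the form $[C_n,Q]\equiv0$, for suitable expressions $C_n$, can be differentiated with respect to the force. Then we compute the response to an oscillating force as a formal series. Finally we read off new identities of the same form from the two leading coefficients of this series.

### 4.1. Differentiating an identity

Define $Y_0=Z_0=\mathbf 1$ and $K_0=C_0=w$. For $n\ge1$, set

$$\begin{aligned}
Y_n&=(\partial+y)Y_{n-1}, & Z_n&=\partial Z_{n-1}+Y_n,\\
K_n&=\partial K_{n-1}+Z_nw, & C_n&=(\partial-y)C_{n-1}+K_n .
\end{aligned}\tag{4.1}$$

Then $Z_1=y$, and $Z_n$ is a polynomial in $y,\dots,\partial^{n-1}y$. By induction, for $n\ge1$,

$$K_n=\partial^nw+y\,\partial^{n-1}w+\cdots,\qquad C_n=(n+1)\,\partial^nw-\frac{n(n-1)}2\,y\,\partial^{n-1}w+\cdots. \tag{4.2}$$

The dots stand for combinations of $\partial^jw$ with $j\le n-2$, whose coefficients are polynomials in $y,\dots,\partial^{n-1}y$.

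By a *relation* we mean the zero map or one of the maps $R_{n,Q}(X)=[C_n,Q]$. For each relation $R$, fix $m=m(R)$ so large that $R$ is a continuous polynomial map from $\mathcal X^m$ to $L^2(\mathbb T^N;\mathbb C)$.

**Lemma 4.2.** *There is a prevalent set $S\subset G_\rho$ with the following property. Let $f\in S$, let $R$ be a relation, and let $X\in\mathcal U^{m(R)}$ solve (3.1) with $R(X)=0$. Then for every $g\in H^\infty$ there is $\dot X\in\mathcal X^{m(R)}$ with*

$$d\mathcal F(X)\dot X=(g\mathbf 1,0),\qquad dR(X)\dot X=0 .$$

*Proof.* The map $\mathcal G=(\mathcal F,R)$ has semi-Fredholm derivatives. Let $g$ belong to a real Fourier basis of $H^0$, and apply Lemma 2.1(b) to the vector $(g\mathbf 1,0,0)$. The forces for which the assertion fails form an $F_\sigma$ set meeting every line parallel to $g$ in a null set.

Remove these sets for all types, relations and basis vectors. The range of $d\mathcal G(X)$ is a closed subspace, so the assertion extends to all $g\in H^\infty$. ∎

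For the rest of this section, fix $f\in S$ and a defect $X$ of $f$. It is smooth by Lemma 3.1(c).

### 4.2. The response to an oscillating force

For $k\in\Pi$, put $\xi=(ik_1+k_2)/2$ and $\eta=(ik_1-k_2)/2$. Conjugation by $e^{ik\cdot x}$ replaces $\partial$ and $\bar\partial$ by

$$D=\partial+\xi,\qquad\bar D=\bar\partial+\eta .$$

We treat $\xi,\eta$ as independent variables. Let $\mathcal S^{a,b}$ be the space of formal series $\sum_{p\le a,\,q\le b}c_{pq}(x,s)\xi^p\eta^q$ with smooth coefficients. Derivatives act on such series through $D$, $\bar D$ and $\partial_3$. Consider the system

$$\Theta'W-\nu\Delta W+\varsigma\,(U\cdot\nabla)W+\Lambda W+\nabla p=h,\qquad\operatorname{div}W=0. \tag{4.3}$$

In the *direct* case, $\Theta'=\Theta$, $\varsigma=1$ and $\Lambda W=(W\cdot\nabla)U$. In the *adjoint* case, $\Theta'=\Theta^*$, $\varsigma=-1$ and $\Lambda W=(\nabla U)^TW$.

**Lemma 4.3.** *Let $(h^z,h^{\bar z},h_3)\in\mathcal S^{-1,0}\times\mathcal S^{0,-1}\times\mathcal S^{-1,-1}$. Then (4.3) has a unique solution*

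$$(W^z,W^{\bar z},W_3,p)\in\mathcal S^{-2,-1}\times\mathcal S^{-1,-2}\times\mathcal S^{-2,-2}\times\mathcal S^{-1,-1}.$$

*Its coefficients are obtained from those of $h$ by differential operators whose coefficients are polynomials in derivatives of $U$ and $\alpha$.*

*Let $a$ be the coefficient of $\eta^{-1}$ in $W^z$. Let $h'$ be the coefficient of $\eta^0$ in $h^z$, and $h''$ that of $\eta^{-1}$ in $h^{\bar z}$. Then*

$$8\nu(D+y)Da=h''-Dh'\quad\text{in the direct case},$$

$$8\nu D(D-y)a=h''-Dh'\quad\text{in the adjoint case}.$$

*Proof.* Write

$$(W^z,W^{\bar z},W_3,p)=(\xi^{-2}\eta^{-1}a_1,\ \xi^{-1}\eta^{-2}a_2,\ \xi^{-2}\eta^{-2}a_3,\ \xi^{-1}\eta^{-1}a_4).$$

Multiply the $z$, $\bar z$, third and divergence equations by $\xi$, $\eta$, $\xi\eta$ and $\xi\eta$, respectively. We obtain a system for power series $a_j$ in $\xi^{-1},\eta^{-1}$. Up to terms containing a factor $\xi^{-1}$ or $\eta^{-1}$, its left-hand sides are

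$$-4\nu a_1+2a_4,\qquad-4\nu a_2+2a_4,\qquad-4\nu a_3+\partial_3a_4,\qquad a_1+a_2 .$$

This leading system is inverted by a differential operator. So the coefficients are determined recursively by total degree.

Let $b$ be the coefficient of $\eta^{-2}$ in $W^{\bar z}$, and $c$ that of $\eta^{-1}$ in $p$. In both cases, the coefficient of $W^z$ in $(\Lambda W)^{\bar z}$ is $\partial U^{\bar z}=-4\nu\,\partial y$. The highest powers of $\eta$ in the $z$, $\bar z$ and divergence equations give

$$\begin{aligned}
-4\nu(D+\varsigma y)a+2c&=h',\\
-4\nu(D+\varsigma y)b-4\nu(\partial y)a+2Dc&=h'',\\
Da+b&=0 .
\end{aligned}$$

Eliminating $b$ and $c$, we get

$$4\nu\big[2D^2a+2\varsigma yDa+(\varsigma-1)(\partial y)a\big]=h''-Dh'.$$

For $\varsigma=\pm1$ these are the two stated equations. ∎

Let $W$ be the solution of the direct system with

$$h^z=-4\nu\xi^{-1}\mathbf 1,\qquad h^{\bar z}=4\nu\eta^{-1}\mathbf 1,\qquad h_3=0. \tag{4.4}$$

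Let $V$ be the solution of the adjoint system with right-hand side

$$(W\cdot\nabla)\Phi+(\nabla\Phi)^TW. \tag{4.5}$$

All components of (4.5) lie in $\mathcal S^{-1,-1}$, so Lemma 4.3 applies. The derivative of $\mathcal L^*\Phi$ with respect to $U$ in a direction $W$ is $-\mathbb P$ applied to (4.5). Thus $(W,V,0)$ is a formal solution of the linearization of (3.1), with force (4.4).

Let $\beta$ and $\Gamma$ be the coefficients of $\eta^{-1}$ in $W^z$ and $V^z$. For (4.4), we have $h''-Dh'=8\nu\mathbf 1$. For (4.5), we have $h'=0$ and $h''=2\beta w$. Hence

$$(D+y)D\beta=\mathbf 1,\qquad 4\nu D(D-y)\Gamma=\beta w .$$

Solving these equations one factor at a time gives the recursions (4.1), and

$$\beta=\sum_{n\ge0}(-1)^nZ_n\xi^{-2-n},\qquad\Gamma=\frac1{4\nu}\sum_{n\ge0}(-1)^nC_n\xi^{-4-n}.$$

Interchanging $z$ with $\bar z$ and $\xi$ with $\eta$ preserves the form of (4.3) and changes the sign of (4.4). Consequently,

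$$V^{\bar z}=\xi^{-1}E_0+\xi^{-2}E_1+\cdots,\qquad E_0=-\frac1{4\nu}\sum_{n\ge0}(-1)^n\,\overline{C_n}\,\eta^{-4-n}. \tag{4.6}$$

Here $E_1$ is a series in $\eta^{-1}$ which we will not need to compute.

The *symbol* $\sigma_R$ of a relation $R$ is the formal series obtained by substituting $(W,V,0)$ into $dR(X)$. Its coefficients are smooth functions of $x$, and its degrees in $\xi$ and $\eta$ are bounded above.

**Lemma 4.4.** *If $R(X)=0$, then $\sigma_R=0$.*

*Proof.* Fix $x_0$ and a cutoff $\chi(x)$, supported in a small ball and equal to $1$ near $x_0$. On this ball, $e^{ik\cdot x}$ is defined for every $k\in\Pi$. Repeat the construction with (4.4) multiplied by $\chi$. By Lemma 4.3, the resulting series $W_\chi,V_\chi,\sigma_\chi$ are supported in the ball and agree with $W,V,\sigma_R$ near $x_0$. It suffices to prove that $\sigma_\chi=0$.

Fix $L>0$. Truncate $W_\chi,V_\chi$ by keeping the terms of total degree at least $-J$, where $J$ is large. Evaluate at $k\in\Pi$ with $|k|\ge1$, and multiply by $e^{ik\cdot x}$. By Lemmas 3.1(c) and 4.3, these fields have the required periodicity or decay in $s$.

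If $J$ is large enough, they satisfy the equations, including the divergence equations, up to $O(|k|^{-L})$ in all the norms involved. Their means are $O(|k|^{-L})$ by integration by parts. So applying $\mathbb P$ changes them by $O(|k|^{-L})$. We obtain a vector $\dot X_k$ in the complexification of $\mathcal X^{m(R)}$ such that

$$d\mathcal F(X)\dot X_k=(g_k\mathbf 1,0)+O(|k|^{-L}),\qquad dR(X)\dot X_k=e^{ik\cdot x}\sigma_\chi^{J}(x;k)+O(|k|^{-L}).$$

Here $g_k$ is a complex steady force. The finite sum $\sigma^J_\chi$ agrees with $\sigma_\chi$ in all total degrees at least $-L$.

Apply Lemma 4.2 to the real and imaginary parts of $g_k$. This gives $\dot X_k'$ with $d\mathcal F(X)\dot X'_k=(g_k\mathbf 1,0)$ and $dR(X)\dot X'_k=0$. Since $d\mathcal F(X)$ has closed range, $\dot X_k-\dot X'_k$ lies within $O(|k|^{-L})$ of its complexified kernel. Let $\mathcal V\subset L^2$ be the image of this kernel under $dR(X)$. It is finite-dimensional, and

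$$\operatorname{dist}\big(e^{ik\cdot x}\sigma^J_\chi(\cdot\,;k),\mathcal V\big)=O(|k|^{-L}). \tag{4.7}$$

Suppose that $\sigma_\chi\neq0$. Let $\sigma^{(l)}$ be its non-zero homogeneous part of highest total degree $l$, and take $L>|l|$. Since $\sigma^{(l)}$ is a Laurent polynomial in $\xi,\eta$, there is $k_0\in\Pi\setminus\{0\}$ with $\sigma^{(l)}(\cdot\,;k_0)\ne0$.

Put $k=rk_0$ in (4.7), divide by $r^l$ and let $r\to\infty$. The distance from $e^{irk_0\cdot x}\sigma^{(l)}(\cdot\,;k_0)$ to $\mathcal V$ then tends to zero. But these functions have constant non-zero norm and converge weakly to zero. This contradicts $\dim\mathcal V<\infty$. ∎

### 4.3. Proof of Theorem 4.1

Let

$$\mathcal Q=\{Q\in\mathcal R:\ [C_n,Q]\equiv0\text{ for all }n\ge0\}.$$

This is a vector space over $\mathbb Q$. By (4.6) and complex conjugation,

$$[E_0,Q]=0\iff\bar Q\in\mathcal Q. \tag{4.8}$$

We show that $\mathcal Q=\mathcal R$ in three claims.

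**Claim 1.** $1\in\mathcal Q$.

Apply Lemma 4.2 to the zero relation. It shows that $g\mathbf 1$ lies in the range of $d\mathcal N$ for every $g\in H^\infty$. By (D1), $\iint\varphi_0\cdot g\,dx\,ds=0$ for all such $g$, so $\int_I\varphi_0\,ds=0$.

Hence $R_{0,1}(X)=0$. By Lemma 4.4, its symbol $[DV^{\bar z},1]$ vanishes. The coefficient of $\xi^0$ in this symbol is $[E_0,1]$, and (4.8) gives the claim.

**Claim 2.** If $Q\in\mathcal Q$, then $\bar Q$, $\bar y\bar Q$ and $\bar\partial\bar Q$ belong to $\mathcal Q$.

By Lemma 4.4, the symbol of $R_{n,Q}$ vanishes for every $n$. Take $n$ larger than the order of all derivatives occurring in $Q$.

The variation of $\partial^jw$ is $D^{j+1}V^{\bar z}$, which has degree at most $j$ in $\xi$. The variations of $\partial^a\bar\partial^by$ and $\partial^a\bar\partial^b\bar y$ have degree at most $a-1$ in $\xi$. So by (4.2), up to terms of degree at most $n-2$ in $\xi$, the symbol equals

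$$(n+1)\,[D^{n+1}V^{\bar z},Q]-\frac{n(n-1)}2\,[D^nV^{\bar z},yQ].$$

By (4.6), the coefficient of $\xi^n$ gives $[E_0,Q]=0$. The coefficient of $\xi^{n-1}$ gives

$$(n+1)^2[\partial E_0,Q]+(n+1)[E_1,Q]-\frac{n(n-1)}2[E_0,yQ]=0 .$$

The left-hand side is a polynomial in $n$ which vanishes for all large $n$, so it vanishes identically. Its value at $n=-1$ gives $[E_0,yQ]=0$. Its leading coefficient then gives $[\partial E_0,Q]=0$. Therefore

$$[E_0,\partial Q]=\partial[E_0,Q]-[\partial E_0,Q]=0 .$$

The claim follows from (4.8).

**Claim 3.** $\mathcal Q=\mathcal R$.

By Claim 2, $\mathcal Q$ is stable under conjugation. It is therefore stable under $\partial$, $\bar\partial$ and multiplication by $y$ and $\bar y$. The set $\{P\in\mathcal R:P\mathcal Q\subset\mathcal Q\}$ is thus a subalgebra containing $y$ and $\bar y$. It is stable under $\partial$, because

$$(\partial P)Q=\partial(PQ)-P\,\partial Q,$$

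and likewise under $\bar\partial$. So it equals $\mathcal R$. Since $1\in\mathcal Q$, we get $\mathcal Q=\mathcal R$.

As $C_0=w$, this proves Theorem 4.1. ∎

## 5. Proof of the Kupka–Smale theorem

### 5.1. Almost sure injectivity

**Lemma 5.1.** *Let $X$ be a defect of type P or C of a force in $G_\rho$. Then for almost every $(x,s_0)\in\mathbb T^N\times I$,*

$$\partial_su_\Pi(x,s_0)\ne0\qquad\text{and}\qquad j^1u(x,s)\ne j^1u(x,s_0)\quad\text{for all }s\ne s_0 .$$

*Proof.* By (F2), each $\partial_su(s)$ is analytic in $x$, and it is non-zero. By Lemma 2.2(a), the open set $O=\{(x,s):\partial_su_\Pi(x,s)\neq0\}$ has full measure.

Fix $s_0$ and a plane $x_*+\Pi$. Consider the points $x$ of this plane for which there is $s\ne s_0$ with $(x,s)\in O$ and $j^1u(x,s)=j^1u(x,s_0)$. We show that they form a set of zero area.

Near such a pair $(x,s)$, choose $i\in\{1,2\}$ with $\partial_su_i\ne0$. The equation $u_i(x,s)=u_i(x,s_0)$ defines a smooth function $s=\tau(x)\neq s_0$ on a piece of the plane. Let $Z$ be the subset of this piece where $j^1u(x,\tau(x))=j^1u(x,s_0)$. Differentiating the defining equation along $\Pi$ shows that $\nabla\tau=0$ on $Z$.

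Suppose that $Z$ has positive area, and let $x_1$ be a density point of $Z$. A smooth function vanishing on $Z$ vanishes to infinite order at $x_1$. Apply this to $\nabla\tau$ and to $u_\Pi(x,\tau(x))-u_\Pi(x,s_0)$. It follows that all jets $j^n$ of $u(\tau(x_1))-u(s_0)$ vanish at $x_1$. By Lemma 2.2(a), $u(\tau(x_1))=u(s_0)$, which contradicts injectivity of the orbit. So $Z$ has zero area, and countably many such sets suffice.

The set of exceptional pairs $(x,s_0)$ is $\sigma$-compact. By Fubini's theorem it is null.

It remains to consider times $s$ in the set $I_x=\{s:(x,s)\notin O\}$, which is null for almost every $x$. Its image under the smooth curve $j^1u(x,\cdot)$ has zero length. The curve is an immersion outside $I_x$, so almost no $s_0$ is mapped into this image. ∎

### 5.2. Absence of defects

**Theorem 5.2.** *No force in the prevalent set $S\subset G_\rho$ has a defect.*

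*Proof.* Suppose that $X$ is a defect of $f\in S$, and write $w=(w_0,\dots,w_d)$. Fix $x$ and $n\ge1$, and put

$$\gamma(s)=j^nu(x,s),\qquad\gamma_l(s)=j^nv_l(x,s).$$

The generators of $\mathcal R$ are complex linear coordinates for these jets. So Theorem 4.1 gives

$$\int_I\Big(w_0\,Q(\gamma)+\sum_{l=1}^dw_l\,dQ(\gamma)\gamma_l\Big)\,ds=0 \tag{5.1}$$

for every polynomial $Q$ on the space of $n$-jets. The curve $\gamma$ is bounded, so (5.1) extends to every smooth $Q$ by $C^1$ approximation.

First we show that $w_l=0$ for $l\ge1$. This concerns types E2, P1 and P2.

In type E2, choose $n$ so that $\gamma_1,\gamma_2$ are independent, using (F2) and Lemma 2.2(a). Testing (5.1) with affine functions vanishing at $\gamma$ gives $w_1=w_2=0$.

In types P1 and P2, take $(x,s_0)$ as in Lemma 5.1. Choose $n$ so that $\gamma'(s_0),\gamma_1(s_0),\dots,\gamma_d(s_0)$ are independent. Since $I$ is compact, a small neighbourhood of $\gamma(s_0)$ meets the curve only in an embedded arc, parametrized by times near $s_0$.

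Fix $l$. Choose a smooth function $h$ on this neighbourhood which vanishes on the arc and satisfies

$$dh(\gamma(s_0))\gamma_{l'}(s_0)=\delta_{ll'}.$$

Put $Q=\vartheta h$ in (5.1), where $\vartheta\ge0$ is a bump function around $\gamma(s_0)$. We get

$$\int_I\vartheta(\gamma)\sum_{l'}w_{l'}\,dh(\gamma)\gamma_{l'}\,ds=0 .$$

As the support of $\vartheta$ shrinks, the normalized measures $\vartheta(\gamma(s))\,ds$ converge to the Dirac mass at $s_0$. Hence $w_l(x,s_0)=0$. This holds almost everywhere, and so everywhere by continuity.

In every type, (5.1) now reads $\int_Iw_0\,Q(\gamma)\,ds=0$. If $I$ is a point, take $Q=1$ to get $w_0=0$. Otherwise take $n=1$. By Lemma 5.1, $\gamma$ is injective on a set of full measure for almost every $x$, and Lemma 2.3 gives $w_0=0$.

Thus $\partial\Phi^{\bar z}=0$. By Lemma 2.2(b), $\Phi=0$, which contradicts (D1). ∎

*Proof of Theorem 1.2.* Assertion (a) follows from Theorem 5.2 and Proposition 3.3(a).

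By Proposition 3.3(b), the forces without defects form a $G_\delta$ subset of each of the spaces in (b). This subset contains $S$, which is dense in $G_\rho$ and hence in every $H^m$, $1\le m\le\infty$. All its elements are Kupka–Smale, which proves (b). ∎

*Proof of Corollary 1.3.* By parabolic smoothing, the critical elements contained in a bounded subset of $H^2$ lie in a compact subset of $H^2$. Suppose that infinitely many of them are equilibria or have period at most $T$. A sequence of distinct ones then converges uniformly to a critical element. This contradicts the isolation of hyperbolic critical elements in (F3).

For $N=2$, all critical elements lie in the global attractor, which is bounded in $H^2$ [CF88]. The set of periods is therefore countable. It remains to exclude those $\tau$ which are rational multiples of a period. ∎
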